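\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{A star-shaped domain whose Gromov width is not attained}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{review}[theorem]{Review}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\CP}{{\mathbb{CP}}}
\newcommand{\op}{\operatorname}
\newcommand{\ev}{\op{ev}}
\newcommand{\pr}{\op{pr}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}
\maketitle

\begin{abstract}
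For every $n\ge4$, we construct a compact star-shaped domain in $\C^n$ with smooth boundary that contains symplectic balls of every capacity less than $1$, but no open symplectic ball of capacity $1$. We also construct two smooth strongly convex bodies at symplectic Banach--Mazur distance zero whose interiors are not symplectomorphic. The obstruction in both cases is an evaluation map on parametrized moduli spaces of $J$--holomorphic lines.
\end{abstract}

\section{Introduction}

Quantitative symplectic geometry measures a domain by asking which model shapes fit inside it. The answer is usually recorded as a supremum, and this paper concerns whether that supremum is achieved.

The basic models are the \emph{ellipsoids}
\[
E(a_1,\dots,a_n):=\Big\{z\in\C^n \;\Big|\; \sum_{i=1}^n \frac{\pi|z_i|^2}{a_i}\le 1\Big\}
\]
and the \emph{balls} $B^{2n}(c):=E(c,\dots,c)$, with the standard symplectic form $\omega$. The \emph{Gromov width} of $Y$ is the supremum of those $c$ for which $B^{2n}(c)$ embeds symplectically in $Y$. Its study began with Gromov's nonsqueezing theorem \cite{gromov}, and Schlenk's survey \cite{schlenk} describes much of what followed. By a \emph{star-shaped domain} we mean a compact domain in $\C^n$ whose boundary is smooth and transverse to the radial vector field.

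Suppose that the dilate $\lambda X$ embeds symplectically in $Y$ for every $\lambda<1$. Does the interior of $X$ embed in $Y$? When $X$ is a ball, this asks whether the Gromov width of $Y$ is attained by an open ball. A disjoint union of infinitely many balls shows that some bound on $Y$ is needed. For toric domains in dimension $4$, the answer is yes, by work of McDuff on ellipsoids and its extension by Cristofaro-Gardiner.

\begin{theorem}[\cite{mcduff,cg}]\label{thm:toric}
Let $X\subset\C^2$ be a concave toric domain and let $Y\subset\C^2$ be a convex toric domain. If $\lambda X$ embeds symplectically in $\op{int}(Y)$ for every $\lambda<1$, then so does $\op{int}(X)$.
\end{theorem}

In general dimension, Pelayo and V\~u Ng\d{o}c obtained the same conclusion from a stronger hypothesis. Here is a special case of their result.

\begin{theorem}[\cite{pv}]\label{thm:pv}
Let $X$ and $Y$ be star-shaped domains. If there are symplectic embeddings $\lambda X\to\op{int}(Y)$ depending smoothly on $\lambda\in(0,1)$, then $\op{int}(X)$ embeds symplectically in $\op{int}(Y)$.
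\end{theorem}

Without such a family, passing to the limit is a recurring difficulty. See, for instance, the discussion of full fillings of tori by open balls in \cite{lms}. A counterexample must involve embeddings that are not isotopic. Such embeddings are known from \cite{mt,fhw,gu}, but we know of no earlier bounded domain whose Gromov width is not attained.

A related problem is to decide how much symplectic capacities know about a domain. This is the \emph{recognition} question of Cieliebak, Hofer, Latschev and Schlenk \cite{chls}. Guggisberg and Ziltener \cite{gz} answered it positively for a class of manifolds having a boundary component of negative helicity. Kerman and Liang \cite{kl} showed that the volume and the Gutt--Hutchings capacities do not suffice to recognize star-shaped domains. All capacities at once are controlled by the \emph{symplectic Banach--Mazur distance} of Ostrover and Polterovich \cite{prsz,usher}. In its coarse form, this is the infimum of $\log\lambda$ over those $\lambda$ admitting symplectic embeddings $\lambda^{-1}Y\to X\to\lambda Y$. The fine form also asks that such compositions be unknotted. Eliashberg and Hofer \cite{eh} showed that domains with different boundary dynamics can have symplectomorphic interiors. The natural question is therefore whether distance zero forces the \emph{interiors} to be symplectomorphic. To our knowledge, this has remained open as well.

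Recently developed tools for families of embeddings bear on both problems. Chaidez and Munteanu \cite{cm} detected homology classes in spaces of ellipsoid embeddings by evaluating parametrized moduli spaces of holomorphic cylinders at their asymptotic orbits. We adapt their method.

\subsection{Main result}

We answer both questions negatively in every dimension $2n\ge8$.

\begin{theorem}[Main theorem]\label{thm:main}
Let $n\ge4$, and let $E\subset\C^n$ be either
\[
\text{\rm(A)}\ \ B^{2n}(1)\qquad\text{or}\qquad\text{\rm(B)}\ \ E(1,1,\tfrac12,\dots,\tfrac12).
\]
Then there are star-shaped domains $X,Y\subset\C^n$ with the following properties.
\begin{itemize}
\item[(a)] For every $\lambda>1$, there is a compactly supported Hamiltonian diffeomorphism $\theta$ of $\C^n$ with
\[
\lambda^{-1}Y\subset\theta(X)\subset\lambda Y\qquad\text{and}\qquad\lambda^{-1}X\subset\theta^{-1}(Y)\subset\lambda X.
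\]
\item[(b)] $E\subset X$.
\item[(c)] There is no symplectic embedding $\op{int}(E)\to Y$.
\end{itemize}
In case {\rm(B)}, the domains $X$ and $Y$ can be taken arbitrarily $C^\infty$--close to $B^{2n}(1)$, and hence strongly convex.
\end{theorem}

The two cases give the following consequences, whose short proofs appear in \S\ref{sec:proof}.

\begin{corollary}\label{cor:width}
For every $n\ge4$, there is a star-shaped domain in $\C^n$ of Gromov width $1$ into which the open ball of capacity $1$ does not embed symplectically.
\end{corollary}

\begin{corollary}\label{cor:bm}
For every $n\ge4$, there are smooth strongly convex bodies $X,Y\subset\C^n$ at coarse and fine Banach--Mazur distance zero such that $\op{int}(X)$ does not embed symplectically in $Y$. In particular, all symplectic capacities of $X$ and $Y$ agree, but their interiors are not symplectomorphic.
\end{corollary}

\begin{remark}[Comparison to \cite{cm}]
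With two points removed, our curves are cylinders running from the center of the embedded ellipsoid out to a Hopf circle at infinity. In \cite{cm}, the asymptotic orbits are isolated, and the evaluation map records a rotation angle. Here the orbits form a manifold, and the evaluation map records which orbit is reached. Area inequalities confine its image to a prescribed open set, and a parametrized moduli space shows that its homology class in that set is an isotopy invariant.
\end{remark}

\begin{remark}[Integer vs field coefficients]
The invariant is an integer $w$. Embedding larger and larger dilates of $E$ forces $2w+1$ to be divisible by larger and larger odd numbers. Any finite number of these conditions can be met, but not all of them. The obstruction disappears with coefficients in a field. A similar mechanism underlies Gray's spaces of the same $n$--type for all $n$ \cite{gray}.
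\end{remark}

\begin{remark}[Remaining cases]
Our construction needs $n\ge4$. It does not decide the two questions in dimensions $4$ and $6$. Nor does it decide whether the Gromov width of a convex body or of a closed manifold is always attained.
\end{remark}

\noindent\textbf{Organization.} In \S\ref{sec:setup}, we fix notation and recall the analytic facts that we use. In \S\ref{sec:proof}, we study the moduli spaces and prove Theorem \ref{thm:main}, assuming a lemma that involves no holomorphic curves. That lemma is proved in \S\ref{sec:tower}.

\section{Geometric setup}\label{sec:setup}

This section introduces notation that treats cases (A) and (B) together, and reviews the facts about holomorphic spheres and subharmonic functions needed in \S\ref{sec:proof}. Homology has integer coefficients throughout.

\subsection{Domains and their shadows}

\begin{notation}[The two cases]
Put $m=2$ in case (A) and $m=n$ in case (B). Write points of $\C^n=\C^m\times\C^{n-m}$ as $(z,y)$, so that $y$ is absent in case (B). In both cases $E=E(a_1,\dots,a_n)$, where $a_i=\frac12$ for $3\le i\le m$ and $a_i=1$ otherwise. For $c>0$, let $E_c:=\sqrt c\,E$. Set
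\[
M:=\CP^m\times\C^{n-m},\qquad Z:=\CP^{m-1}\times\C^{n-m}.
\]
We regard $Z$ as the divisor at infinity $M\setminus\C^n$, and write $\pr(z,y):=([z],y)\in Z$ for $z\ne0$. Let $\ell\subset Z$ be the line $\{z_3=\dots=z_m=0,\ y=0\}$. Its class generates $H_2(Z)$.
\end{notation}

\begin{notation}[Coordinates on $Z$]
Represent a point of $Z$ by $(z,y)$ with $\pi|z|^2=1$, and with $z_2>0$ if $z_2\neq0$. Put
\[
s:=\pi|z_1|^2,\qquad \nu:=(z_3,\dots,z_m,y)\in\C^{n-2}.
\]
The functions $s$ and $|\nu|^2$ are smooth on all of $Z$, and $\ell=\{|\nu|=0\}$. The pair $(z_1,\nu)$ gives Darboux coordinates, for the symplectic form reduced from $\{\pi|z|^2=1\}$, on the product region
\[
Z^\circ:=\{s<\tfrac78\}\times\{\pi|\nu|^2<\tfrac18\}\subset Z.
\]
We call a function on $Z$ \emph{symmetric} if it is invariant under rotation of $z_1$.
\end{notation}

\begin{definition}[Domains and shadows]
Given $f:Z\to\R$, let $X_f\subset\C^n$ be the closure of
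\[
\{(z,y)\mid z\ne0,\ \pi|z|^2\le f(\pr(z,y))\}.
\]
The \emph{shadow} of a compact set $Y\subset\C^n$ is the function $S_Y:Z\to\R$ given by
\begin{equation}\label{eq:shadow}
S_Y([v],y^+):=\max_{(z,y)\in Y}\big(\pi|\langle z,v\rangle|^2-\pi|y-y^+|^2\big),\qquad |v|=1.
\end{equation}
\end{definition}

\subsection{Holomorphic spheres and subharmonic functions}

\begin{review}[Holomorphic spheres]\label{rev:spheres}
We use the following results from \cite[Chapters 2, 3 and 5]{ms}. A nonconstant $J$--holomorphic sphere that is not multiply covered has an open dense set of injective points. Such a sphere is \emph{regular} if its linearized Cauchy--Riemann operator is surjective. Regular spheres in a class $A$ form a canonically oriented manifold of dimension $2n+2c_1(A)$, before dividing by reparametrization. Regularity holds for generic $J$, and its parametric version holds for generic paths of $J$. For this, it suffices to perturb $J$ in an open set met by all the spheres. Finally, spheres of bounded area in a compact set have subsequences converging to stable maps.
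\end{review}

\begin{review}[Subharmonic functions]\label{rev:sub}
Normalize $dd^c=\frac{i}{2\pi}\partial\bar\partial$, so that $dd^c(\pi|z|^2)=\omega$ and $dd^c\log|\zeta|^2$ is the unit mass at $0\in\C$. We recall three facts \cite{ransford}.
\begin{itemize}
\item[$\cdot$] The upper regularization of a locally bounded above supremum of subharmonic functions is subharmonic.
\item[$\cdot$] If $g\not\equiv-\infty$ is subharmonic and $g\le c\log|\zeta|^2+O(1)$ near $0$, then $dd^cg$ has mass at least $c$ at $0$.
\item[$\cdot$] If $g$ is locally a difference of subharmonic functions on $\C$, then for almost every $\varrho$, the mass of $dd^cg$ on $\{|\zeta|<\varrho\}$ is the derivative, with respect to $\log\varrho^2$, of the mean of $g$ over $\{|\zeta|=\varrho\}$.
\end{itemize}
For $\mu\ge0$, let $\eta(\mu):=\mu-\mu\log\mu$, with the convention $0\log0=0$. Then $\eta\le1$, and for $x\ge0$ we have
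\begin{equation}\label{eq:legendre}
\mu\log x+\eta(\mu)\le x,\qquad\text{with equality when }\mu=x.
\end{equation}
\end{review}

\section{Proof of the main result}\label{sec:proof}

Here we prove Theorem \ref{thm:main}, deferring Lemma \ref{lem:tower} to \S\ref{sec:tower}. The argument runs as follows.

An embedding of $E_c$ in $Y$ determines a $2$--dimensional family of holomorphic lines, each with area at least $c$ inside $Y$. The area of such a line in $Y$ is at most the shadow of $Y$ at its point at infinity. Evaluation at infinity therefore gives a $2$--cycle in $\{S_Y\ge c\}$. If all of $\op{int}(E)$ embeds, then parametrized moduli spaces show that the cycles for different $c<1$ represent a single homology class. We design $Y$ so that suitable cycles exist for each $c<1$, but no single class works for every $c$.

\subsection{Moduli spaces of lines}

Throughout this subsection, $Y\subset\C^n$ is compact and $\varphi:\op{int}(E)\to Y$ is a symplectic embedding. Let $J_0$ be the standard complex structure on $M$. Fix a product K\"ahler form on $M$ that agrees with $\omega$ near $Y$.

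\begin{definition}[Almost complex structures]
Let $\cJ$ be the space of tame almost complex structures on $M$ that equal $J_0$ outside $\op{int}(Y)$. For $0<c<1$, let $\cJ(c)\subset\cJ$ consist of those that equal $\varphi_*J_0$ on $\varphi(E_c)$. These spaces are nonempty and path connected, and $\cJ(c')\subset\cJ(c)$ when $c'\ge c$.
\end{definition}

\begin{definition}[Moduli spaces]
For $J\in\cJ$, let $\cM(J)$ be the space of $J$--holomorphic spheres $u:S^2\to M$ in the class of a line with $u(0)=\varphi(0)$, modulo reparametrizations fixing $0$. For a path $\mathfrak J=\{J_p\}_{p\in[0,1]}$ in $\cJ$, let
\[
\cM(\mathfrak J):=\{(p,u)\mid p\in[0,1],\ u\in\cM(J_p)\}.
\]
Let $\cL$ denote the complex line bundle over either space whose fiber is the cotangent line of the domain at $0$.
\end{definition}

Each $u\in\cM(J)$ has intersection number $1$ with $Z$ and is not contained in $Z$. Since $J=J_0$ near $Z$, it meets $Z$ transversely in a single point. We denote this point by $\ev(u)$.

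\begin{lemma}[Compactness]\label{lem:compact}
The spaces $\cM(J)$ and $\cM(\mathfrak J)$ are compact, and none of their curves is multiply covered.
\end{lemma}

\begin{proof}
The $y$--component of $u$ is holomorphic wherever $u\notin Y$. By the maximum principle, $|y\circ u|\le\max_Y|y|$, so all the curves lie in a fixed compact set. The class of a line generates $\pi_2(M)$. It is therefore neither a multiple class nor a sum of two or more classes of nonconstant holomorphic spheres. A limiting stable map thus has one nonconstant component. It has no constant components, because there is only one marked point.
\end{proof}

\begin{lemma}[Transversality]\label{lem:trans}
Let $\mathcal K$ be $\cJ$ or $\cJ(c)$.
\begin{itemize}
\item[(a)] A generic $J\in\mathcal K$ is regular, meaning that $\cM(J)$ is cut out transversely. It is then a closed oriented manifold of dimension $2m-2$. The structure $J_0\in\cJ$ is regular.
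\item[(b)] Any two regular elements of $\mathcal K$ are joined by a path $\mathfrak J$ in $\mathcal K$ for which $\cM(\mathfrak J)$ is a compact oriented cobordism between their moduli spaces.
\end{itemize}
\end{lemma}

\begin{proof}
Every curve joins $\varphi(0)$ to $Z$, so it meets the open set $\op{int}(Y)\setminus\varphi(E_c)$, where $J$ may be varied freely. It therefore has an injective point there. The point constraint does not affect the argument of Review \ref{rev:spheres}. Indeed, consider the universal linearized operator, restricted to sections vanishing at $0$. An element of its cokernel solves the adjoint equation on $S^2\setminus\{0\}$ and vanishes near that injective point, so it is zero by unique continuation.

The dimension is $2n+2(m+1)-2n-4=2m-2$, and compactness is Lemma \ref{lem:compact}. For $J_0$, the bundle $u^*TM$ is a sum of line bundles of nonnegative degree. Hence $H^1(u^*TM\otimes\mathcal O(-1))=0$, which is regularity with one point constraint.
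\end{proof}

We cut these spaces down to surfaces with sections of $\cL^{\oplus(m-2)}$. In case (A), this bundle has rank zero and no cutting takes place.

\begin{lemma}[Curve count]\label{lem:count}
Let $J\in\cJ$ be regular, and let $\Sigma\subset\cM(J)$ be the zero set of a transverse section of $\cL^{\oplus(m-2)}$. Then $\ev_*[\Sigma]=[\ell]$ in $H_2(Z)$.
\end{lemma}

\begin{proof}
The bundle and the map $\ev$ extend over the cobordisms of Lemma \ref{lem:trans}(b), so we may take $J=J_0$. Then $\cM(J_0)$ consists of the straight lines through $\varphi(0)$. The map $\ev$ identifies it with a slice $\CP^{m-1}\times\{y\}$ of $Z$, and identifies $\cL$ with $\mathcal O(1)$.
\end{proof}

For $J\in\cJ(c)$, the map $\varphi^{-1}\circ u$ is holomorphic near $0$. The derivatives at $0$ of its components $3,\dots,m$ define a section $\sigma$ of $\cL^{\oplus(m-2)}$. The next two lemmas locate the image of its zero set. They are variants of the area estimates in Gromov's nonsqueezing argument, proved by comparing plurisubharmonic functions as in the theory of Lelong numbers \cite{demailly}. Write
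\[
\mathcal A(u):=\int_{u^{-1}(Y)}u^*\omega .
\]

\begin{lemma}[Lower area bound]\label{lem:lower}
If $J\in\cJ(c)$, $u\in\cM(J)$ and $\sigma(u)=0$, then $\mathcal A(u)\ge c$.
\end{lemma}

\begin{proof}
Let $\Omega:=u^{-1}(\varphi(\op{int}E_c))$. The map $v=\varphi^{-1}\circ u:\Omega\to\op{int}(E_c)$ is proper and holomorphic. Its component $v_i$ vanishes at $0$ to order at least $1/a_i$. Fix $0<c'<c$, and let $g$ be the upper regularization of
\[
\sup\Big\{\sum_i\big(\mu_i\log(\pi|v_i|^2)+\eta(\mu_i)\big)\;\Big|\;\mu_i\ge0,\ \sum_i\frac{\mu_i}{a_i}\ge c'\Big\}.
\]
By (\ref{eq:legendre}), the function $g$ is subharmonic, and it equals $\pi|v|^2$ outside the compact set $v^{-1}(E_{c'})$. The total mass of $dd^cg$ is therefore $\int_\Omega v^*\omega$.

For some constant $C$ and all small $\zeta$, we have $\log(\pi|v_i|^2)\le a_i^{-1}\log(C|\zeta|^2)<0$ for every $i$. Hence $g\le c'\log(C|\zeta|^2)+n$ near $0$, and $dd^cg$ has mass at least $c'$ there. Since $u^*\omega\ge0$ on $u^{-1}(Y)$, we get $\mathcal A(u)\ge c'$. Now let $c'\to c$.
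\end{proof}

\begin{lemma}[Upper area bound]\label{lem:upper}
If $J\in\cJ$ and $u\in\cM(J)$, then $\mathcal A(u)\le\max\{S_Y(\ev(u)),0\}$.
\end{lemma}

\begin{proof}
Fix $t>\max\{S_Y(\ev(u)),0\}$. After a unitary change of $z$ and a translation of $y$, we may assume that $\ev(u)=([1:0:\dots:0],0)$. Parametrize $u$ so that it meets $Z$ at $\infty$. Its components are holomorphic outside the compact set $\Omega:=u^{-1}(Y)\subset\C$. As $\zeta\to\infty$, they satisfy
\[
z_1=\alpha\zeta+O(1)\ \text{ with }\alpha\neq0,\qquad z_2,\dots,z_m=O(1),\qquad y=O(1/\zeta).
\]

For $2\le i\le m$, the component $z_i$ extends to a smooth map $S^2\to\C$. It has total area zero, and nonnegative area outside $\Omega$. Its contribution to $\mathcal A(u)$ is thus at most zero. It remains to bound $\int_\Omega u^*\omega'$, where $\omega'$ is the part of $\omega$ in the variables $z_1$ and $y$.

Let $R_1:=\pi|z_1|^2$ and $R_2:=\pi|y|^2$, viewed as functions of $\zeta$. On $\C\setminus\Omega$, let $g$ be the upper regularization of
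\[
\sup\big\{\mu_1\log R_1+\eta(\mu_1)+\mu_2\log R_2+\eta(\mu_2)\;\big|\;\mu_1,\mu_2\ge0,\ \mu_1-\mu_2\le t\big\}.
\]
By (\ref{eq:legendre}), the function $g$ is subharmonic, and it equals $R_1+R_2$ wherever $R_1-R_2<t$. By (\ref{eq:shadow}), this inequality holds near $\Omega$. So $e:=R_1+R_2-g$ extends by zero over $\Omega$. The measure
\[
\mathfrak m:=u^*\omega'-dd^ce
\]
equals $u^*\omega'$ on $\Omega$, and equals $dd^cg\ge0$ elsewhere.

For large $|\zeta|$, we have $R_1\ge1$, and $R_1R_2$ is bounded. Using $\mu_1\le t+\mu_2$ and (\ref{eq:legendre}), we find
\begin{equation}\label{eq:growth}
g\le t\log R_1+R_1R_2+1\le t\log|\zeta|^2+O(1).
\end{equation}
By Stokes' theorem and Review \ref{rev:sub}, for almost every large $\varrho$, the mass $\mathfrak m(\{|\zeta|<\varrho\})$ is the derivative of the circular mean of $g$ with respect to $\log\varrho^2$. This mean is convex in $\log\varrho^2$, so (\ref{eq:growth}) bounds its derivative by $t$. Therefore $\int_\Omega u^*\omega'=\mathfrak m(\Omega)\le t$.
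\end{proof}

We can now state the obstruction.

\begin{proposition}[Persistent class]\label{prop:persist}
Suppose that $\op{int}(E)$ embeds symplectically in the compact set $Y$. Let $U_0,U_1,\dots$ be open subsets of $Z$ with $U_j\subset U_0$, and suppose that each $U_j$ contains $\{S_Y\ge c_j\}$ for some $c_j<1$. Then there is a class $\xi\in H_2(U_0)$ that maps to $[\ell]\in H_2(Z)$ and lies in the image of $H_2(U_j)$ for every $j$.
\end{proposition}

\begin{proof}
After increasing the $c_j$, we may assume that $c_j\ge c_0>0$. Choose a regular $I_j\in\cJ(c_j)$. By Lemmas \ref{lem:lower} and \ref{lem:upper}, the zero set of $\sigma$ on $\cM(I_j)$ is a compact subset of $\ev^{-1}(U_j)$. The zero set $\Sigma_j$ of a small transverse perturbation of $\sigma$ is then a closed oriented surface in $\ev^{-1}(U_j)$. The class $\xi_j:=\ev_*[\Sigma_j]\in H_2(U_j)$ is independent of the small perturbation.

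Both $I_0$ and $I_j$ lie in $\cJ(c_0)$. Join them by a path $\mathfrak J$ in $\cJ(c_0)$ as in Lemma \ref{lem:trans}(b). The section $\sigma$ extends over $\cM(\mathfrak J)$, and the same two lemmas place its zero set in $\ev^{-1}(U_0)$. A small transverse perturbation gives an oriented bordism from $\Sigma_0$ to $\Sigma_j$ inside $\ev^{-1}(U_0)$. Thus $\xi_j$ maps to $\xi:=\xi_0$. By Lemma \ref{lem:count}, the class $\xi$ maps to $[\ell]$.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:main} and its corollaries}

The domains are built from the following data, which we construct in \S\ref{sec:tower}.

\begin{lemma}\label{lem:tower}
There are odd integers $1=N_0<N_1<\cdots$, each dividing the next, open sets $W_j$ with $\ell\subset W_j\subset W_0\subset Z\cap\{\pi|y|^2<1\}$, symmetric smooth functions $\chi_j:Z\to[0,1]$, and a diffeomorphism $\psi$ of $Z$, with the following properties.
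\begin{itemize}
\item[(a)] The map $\psi$ is supported in $Z^\circ$ and commutes with rotation of $z_1$.
\item[(b)] The function $\chi_j$ has compact support in $W_j$ and equals $1$ near $\ell$. Both $\chi_j$ and $W_j$ are preserved by $\psi^{N_j}$.
\item[(c)] The group $H_2(W_0)$ has a basis $[\ell],T$, where $T$ maps to zero in $H_2(Z)$, such that
\[
\psi_*[\ell]=[\ell]+T,\qquad\psi_*T=T.
\]
The image of $H_2(W_j)$ in $H_2(W_0)$ is spanned by $[\ell]$ and $N_jT$.
\item[(d)] There is a compactly supported Hamiltonian diffeomorphism $\Psi$ of $\C^n$ such that $\Psi(X_f)=X_{f\circ\psi^{-1}}$ for every symmetric $f$ satisfying $\frac12\le f\le1$ on $\{\pi|y|^2\le1\}$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $k_j:=(N_j-1)/2$. For $i\le j$, the ratio $N_j/N_i$ is odd, so
\begin{equation}\label{eq:congruence}
k_j\equiv k_i\pmod{N_i}.
\end{equation}
Put $\chi_j':=\chi_j\circ\psi^{-k_j}$ and $W_j':=\psi^{k_j}(W_j)$. Then $W_j'\subset W_0'=W_0$.

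(Construction) For points $x=([v],y^+)$ and $x'=([v'],y)$ of $Z$, with $|v|=|v'|=1$, let
\[
\Delta(x,x'):=1-|\langle v',v\rangle|^2+\pi|y-y^+|^2.
\]
This function vanishes only on the diagonal. Given a small $\delta>0$, choose $\epsilon_j>0$ such that:
\begin{itemize}
\item[(i)] $\epsilon_j\le2^{-j-2}$, and $\epsilon_j(1-\chi_j)\le2^{-j-2}\pi|\nu|^2$ on $Z$;
\item[(ii)] $\epsilon_j(1-\chi_j)$ and $\epsilon_j(1-\chi_j')$ have $C^{j+1}$--norm at most $2^{-j}\delta$;
\item[(iii)] $\epsilon_j\le\Delta(x,x')$ whenever $x\notin W_j'$ and $x'\in\op{supp}(\chi_j')$.
\end{itemize}
Lemma \ref{lem:tower}(b) makes these choices possible. In case (A), let $\rho$ be a smooth unbounded function of $|y|$ that vanishes for $\pi|y|^2\le1$ and has positive derivative elsewhere. In case (B), let $\rho=0$. Define
\[
f:=1-\rho-\sum_j\epsilon_j(1-\chi_j),\qquad f':=1-\rho-\sum_j\epsilon_j(1-\chi'_j),
\]
and set $X:=X_f$ and $Y:=X_{f'}$. The functions $f$ and $f'$ are smooth and symmetric, and they take values in $[\frac12,1]$ where $\pi|y|^2\le1$.

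In case (B), condition (ii) shows that $f$ and $f'$ tend to $1$ in $C^\infty$ as $\delta\to0$. So $X$ and $Y$ are as close to the ball as we wish.

In case (A), the domains are compact because $\rho$ is unbounded. Consider the derivative of $\pi|z|^2-f$ along the radial vector field at a boundary point of $X$. Where $\pi|y|^2\le1$, we have $\pi|z|^2\ge\frac12$, and the derivative is at least $1-O(\delta)$. Elsewhere $f$ depends only on $|y|$, and the derivative is $2\pi|z|^2+|y|\rho'>0$. Thus $X$ is star-shaped with smooth boundary, and likewise for $Y$.

(Part (a)) By (\ref{eq:congruence}) and Lemma \ref{lem:tower}(b), we have $\chi_i\circ\psi^{-k_j}=\chi_i'$ for all $i\le j$. Hence
\[
\sup|f\circ\psi^{-k_j}-f'|=\sup|f-f'\circ\psi^{k_j}|\le\sum_{i>j}\epsilon_i,
\]
and both differences vanish where $\pi|y|^2\ge1$. By Lemma \ref{lem:tower}(d), for large $j$ the domain $\Psi^{k_j}(X)$ differs from $Y$ only in an arbitrarily small neighborhood of $\partial Y$. Similarly, $\Psi^{-k_j}(Y)$ differs from $X$ only near $\partial X$. So $\theta=\Psi^{k_j}$ satisfies (a) for large $j$.

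(Part (b)) By (i), we have $f\ge1-\frac12\pi|\nu|^2$ where $\pi|y|^2\le1$. In case (A), the ball $E$ is given by $\pi|z|^2\le1-\pi|\nu|^2$. In case (B), the ellipsoid $E$ is given by $\pi|z|^2\le(1+\pi|\nu|^2)^{-1}$, and this bound is at most $1-\frac12\pi|\nu|^2$ because $\pi|\nu|^2\le1$. In both cases $E\subset X$.

(Part (c)) We claim that
\begin{equation}\label{eq:localize}
S_Y(x)\le1-\epsilon_j\qquad\text{for all }x\notin W_j'.
\end{equation}
Let $x=([v],y^+)\notin W'_j$, and let $(z,y)\in Y$ with $z\neq0$. Put $x'=\pr(z,y)$. Since $\pi|z|^2\le f'(x')\le1$, we have
\[
\pi|\langle z,v\rangle|^2-\pi|y-y^+|^2\le\min\{f'(x'),\,1-\Delta(x,x')\}.
\]
If $x'\notin\op{supp}(\chi_j')$, then $f'(x')\le1-\epsilon_j$. Otherwise, $1-\Delta(x,x')\le1-\epsilon_j$ by (iii). Points with $z=0$ contribute at most $0$ to (\ref{eq:shadow}). This proves (\ref{eq:localize}).

Now suppose that $\op{int}(E)$ embeds symplectically in $Y$. By (\ref{eq:localize}), Proposition \ref{prop:persist} applies with $U_j=W_j'$ and $c_j=1-\epsilon_j/2$. The resulting class maps to $[\ell]$ in $H_2(Z)$, so it has the form
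\[
\xi=[\ell]+wT\in H_2(W_0)\qquad\text{for some }w\in\Z.
\]
By Lemma \ref{lem:tower}(c), the image of $H_2(W_j')$ is spanned by $[\ell]+k_jT$ and $N_jT$. Since $\xi$ lies in this image, $w\equiv k_j\pmod{N_j}$. Thus $N_j$ divides $2w+1$ for every $j$. As $N_j\to\infty$, this forces $2w+1=0$, which is impossible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:width}]
Take $Y$ from case (A). By (a) and (b), the map $\theta$ embeds $\lambda^{-1}B^{2n}(1)$ in $Y$, so the Gromov width is at least $1$. By (c), neither the open ball of capacity $1$ nor any larger ball embeds.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bm}]
Take $X$ and $Y$ from case (B). Part (a) gives embeddings $\lambda^{-1}Y\to X\to\lambda Y$ and $\lambda^{-1}X\to Y\to\lambda X$ whose compositions are the inclusions. So both distances vanish. Any capacity $c$, being monotone and conformal, satisfies $\lambda^{-2}c(Y)\le c(X)\le\lambda^2c(Y)$ for all $\lambda>1$. Finally, an embedding of $\op{int}(X)$ in $Y$ would restrict to $\op{int}(E)$, contradicting (c).
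\end{proof}

\section{A tower of twisted neighborhoods}\label{sec:tower}

It remains to prove Lemma \ref{lem:tower}. In \S\ref{sub:adding}, we construct a Hamiltonian diffeomorphism with a nested sequence of periodic balls. In \S\ref{sub:suspension}, we suspend it to a flow with nested invariant tubes. In \S\ref{sub:twist}, we use this flow to twist the line $\ell$.

\subsection{An adding machine}\label{sub:adding}

The following is a standard construction by successive approximation, in the spirit of \cite{ak}. This is where we need $n\ge4$.

\begin{lemma}\label{lem:adding}
There are open balls $D_0\supset D_1\supset\cdots$ in $\C^{n-3}$ with a common point, odd integers $1=N_0<N_1<\cdots$, each dividing the next, and a Hamiltonian isotopy compactly supported in $D_0$, whose time one map $g$ has the following properties for every $j$.
\begin{itemize}
\item[(a)] The sets $g^i(D_j)$, for $0\le i<N_j$, are pairwise disjoint.
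\item[(b)] The map $g^{N_j}$ restricts to a compactly supported diffeomorphism of $D_j$.
\end{itemize}
\end{lemma}

\begin{proof}
Start with any ball $D_0$ and with $h_0=\op{Id}$. Suppose that we have a Hamiltonian diffeomorphism $h_j$ such that the sets $h_j^i(D_j)$, for $0\le i<N_j$, are disjoint and $h_j^{N_j}=\op{Id}$ on $D_j$. Then any diffeomorphism $r$ compactly supported in $D_j$ satisfies
\begin{equation}\label{eq:return}
(h_j\circ r)^i=h_j^i\circ r\quad\text{on }D_j,\qquad 1\le i\le N_j.
\end{equation}

Choose an autonomous Hamiltonian, compactly supported in $D_j$, whose flow near the center of $D_j$ is rotation by $e^{2\pi it}$ about the center. Let $r_j$ be its time $1/d_j$ map, for an odd integer $d_j\ge3$. Let $D_{j+1}$ be a small ball, with closure in the rotating region, whose $d_j$ rotated copies are disjoint. Set $h_{j+1}:=h_j\circ r_j$ and $N_{j+1}:=d_jN_j$. By (\ref{eq:return}), we have $h_{j+1}^{N_j}=r_j$ on $D_j$, so the inductive hypothesis holds for $j+1$.

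The isotopy from the identity to $r_j$ tends to the constant isotopy in $C^\infty$ as $d_j\to\infty$. If the $d_j$ grow fast enough, the composed isotopies therefore converge in $C^\infty$. The limit is a symplectic isotopy compactly supported in $D_0$, and so it is Hamiltonian. For each $j$, its time one map has the form $g=h_j\circ r$, with $r$ compactly supported in $D_j$. Properties (a) and (b) follow from (\ref{eq:return}).
\end{proof}

\subsection{Nested invariant tubes}\label{sub:suspension}

\begin{lemma}\label{lem:tubes}
There is a Hamiltonian $H$, compactly supported in the ball $\{\pi|\nu|^2<\frac18\}\subset\C^{n-2}$, with flow $\Phi^t$, and there are flow invariant open subsets $C_j\subset C_0$ of this ball containing $0$, with the following properties.
\begin{itemize}
\item[(a)] There are fiber bundles $t_j:C_j\to\R/N_j\Z$ with contractible fibers, such that $t_j(0)=0$, $t_j\circ\Phi^t=t_j+t$, and $t_j\equiv t_0\pmod 1$.
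\item[(b)] Let $B_j:=t_j^{-1}\big((-\frac14,\frac14)\big)$. There are smooth functions $\gamma_j$ and $\beta_j$ with values in $[0,1]$, equal to $1$ near $0$, and compactly supported in $C_j$ and $B_j$ respectively. The function $\gamma_j$ is flow invariant, and $\beta_j$ is invariant under $\Phi^{N_j}$.
\end{itemize}
\end{lemma}

\begin{proof}
After reparametrizing time, the isotopy of Lemma \ref{lem:adding} is generated by a Hamiltonian $G(q,w)$ that is $1$--periodic in the time $q$ and compactly supported in $D_0$. On $T^*(\R/\Z)\times\C^{n-3}$, with coordinates $(q,p,w)$, let $H:=p+G(q,w)$. Its flow moves $q$ at unit speed and moves $w$ by the isotopy.

Let $C_j$ be the union of the orbits through the slice
\[
F_j:=\{q=0,\ |H|<1,\ w\in D_j\}\cong(-1,1)\times D_j.
\]
By Lemma \ref{lem:adding}, the first return time to $F_j$ is $N_j$, and the return map is $\op{Id}\times g^{N_j}$. So $C_j$ is the mapping torus of this map, and the time elapsed since $F_j$ defines $t_j$. Take as base point the point with $q=H=0$ and with $w$ a common point $w_*$ of the balls $D_j$.

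Let $b:\R\to[0,1]$ be compactly supported in $(-1,1)$ and equal to $1$ near $0$. Choose a compactly supported function $D_j\to[0,1]$ that equals $1$ near $w_*$ and on the support of $g^{N_j}|_{D_j}$. Its product with $b(H)$ is invariant under the return map, so it extends to a flow invariant function $\gamma_j$ on $C_j$. Put $\beta_j:=b(4t_j)\gamma_j$ on $B_j$, extended by zero.

A bounded annulus in $T^*(\R/\Z)$ embeds symplectically in $\C$. We may therefore embed a neighborhood of $\overline{C_0}$ in $\C^{n-2}$, and cut off $H$ away from $\overline{C_0}$. Finally, translate the base point to $0$ and conjugate by a dilation, so that everything lies in the required ball. The conjugated flow is still Hamiltonian.
\end{proof}

\subsection{Twisting the line}\label{sub:twist}

\begin{proof}[Proof of Lemma \ref{lem:tower}]
Let $\tau(s)$ be a smooth function that equals $1$ for $s\le\frac14$ and $0$ for $s\ge\frac34$. Define
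\[
\psi(z_1,\nu):=(z_1,\Phi^{\tau(s)}(\nu))\quad\text{on }Z^\circ,
\]
and extend $\psi$ by the identity. This gives (a).

Choose nonincreasing radii $\delta_j>0$ with $\{|\nu|<\delta_j\}\subset B_j$. Let $W_j$ be the union of the three open sets
\[
\begin{aligned}
W_j^-&:=\{s<\tfrac12,\ \nu\in B_j\},\\
W_j^0&:=\{\tfrac18<s<\tfrac78,\ \nu\in C_j\},\\
W_j^+&:=\{s>\tfrac12,\ |\nu|<\delta_j\}.
\end{aligned}
\]
Since $B_j\subset B_0$ and $C_j\subset C_0$, we have $\ell\subset W_j\subset W_0$.

(Part (b)) Let $\alpha(s)\in[0,1]$ be compactly supported in $(\frac18,\frac78)$ and equal to $1$ on $[\frac14,\frac34]$. Let $\beta_j^+\in[0,1]$ be a smooth function of $|\nu|$ that equals $1$ near $0$ and is compactly supported in $\{|\nu|<\delta_j\}$. Define
\[
\chi_j:=\begin{cases}\alpha\gamma_j+(1-\alpha)\beta_j&\text{if }s\le\frac12,\\ \alpha\gamma_j+(1-\alpha)\beta_j^+&\text{if }s\ge\frac12,\end{cases}
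\]
where the terms involving $\gamma_j$ and $\beta_j$ are extended by zero outside $Z^\circ$. This function is smooth and symmetric, has compact support in $W_j$, and equals $1$ near $\ell$.

For $s\ge\frac34$, the map $\psi$ is the identity. For $\frac14\le s\le\frac34$, the slice of $W_j$ is $C_j$ and $\chi_j=\gamma_j$, and both are flow invariant. For $s\le\frac14$, the map $\psi^{N_j}$ acts by $\Phi^{N_j}$, which preserves $B_j$, $C_j$, $\beta_j$ and $\gamma_j$. So $\psi^{N_j}$ preserves $W_j$ and $\chi_j$.

(Part (c)) The set $W_j^0$ is the product of an annulus with $C_j$, so it is homotopy equivalent to a $2$--torus. The sets $W_j^\pm$ are disjoint and contractible. Each meets $W_j^0$ in a set homotopy equivalent to the core circle of the annulus. By the Mayer--Vietoris sequence, $H_2(W_j)$ is freely generated by $[\ell]$ and the class $T_j$ of the torus. By Lemma \ref{lem:tubes}(a), the inclusion $C_j\subset C_0$ acts on $H_1\cong\Z$ as multiplication by $N_j$. Hence $T_j$ maps to $\pm N_jT_0$. The class $T_0$ vanishes in $H_2(Z)$, because $W_0^0$ lies in the contractible set $Z^\circ$.

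On $W_0^0$, the map $\psi$ is isotopic to the identity, so it fixes $T_0$. The sphere $\psi(\ell)$ agrees with $\ell$ for $s\ge\frac34$. Over $\frac14\le s\le\frac34$, it follows the orbit segment from $0$ to $\Phi^1(0)$. For $s\le\frac14$, it is a disc with $\nu=\Phi^1(0)$. Slide this disc back to $\nu=0$ along a path in $B_0$. This shows that $\psi_*[\ell]-[\ell]$ is represented by the product of the core circle with a loop in $C_0$ on which $t_0$ has degree $\pm1$. We can thus take $T:=\psi_*[\ell]-[\ell]=\pm T_0$.

(Part (d)) Let $K:=\tau(s)H(\nu)$ on $Z^\circ$, extended by zero to $Z$, and write $r:=\pi|z|^2$. Choose a function $\kappa(r)$, compactly supported in $(0,\infty)$, which on $[\frac14,2]$ equals $1$ in case (A) and equals $r$ in case (B). Let $\Psi$ be the time one map of the compactly supported Hamiltonian $\kappa(r)\cdot(K\circ\pr)$ on $\C^n$. This Hamiltonian is invariant under rotation of $z_1$ and under scalar rotation of $z$, so its flow preserves $r$ and $s$.

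Consider the region $\frac14\le r\le2$. In case (A), the flow rotates $z_1$ and $z_2$, and moves $y=\nu$ by $\Phi^{t\tau(s)}$. In case (B), it is the homogeneous lift of the flow of $K$ on $\CP^{n-1}$, which rotates $z_1$ and moves $\nu$ by $\Phi^{t\tau(s)}$. In both cases, $\pr\circ\Psi$ and $\psi\circ\pr$ differ on this region only by a rotation of $z_1$, which does not change a symmetric function.

Where $\pi|y|^2\ge1$, both $\Psi$ and $\psi$ are the identity. Where $\pi|y|^2<1$, points with $r<\frac14$ lie in both $X_f$ and $X_{f\circ\psi^{-1}}$, and points with $r>2$ lie in neither. Therefore $\Psi(X_f)=X_{f\circ\psi^{-1}}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ak} D. Anosov and A. Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. 23 (1970).

\bibitem{cm} J. Chaidez and M. Munteanu, \emph{Essential tori in spaces of symplectic embeddings}, arXiv preprint (2019).

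\bibitem{chls} K. Cieliebak, H. Hofer, J. Latschev and F. Schlenk, \emph{Quantitative symplectic geometry}, in Dynamics, ergodic theory, and geometry, MSRI Publ. 54 (2007).

\bibitem{cg} D. Cristofaro-Gardiner, \emph{Symplectic embeddings from concave toric domains into convex ones}, J. Differential Geom. 112 (2019).

\bibitem{demailly} J.-P. Demailly, \emph{Monge--Amp\`ere operators, Lelong numbers and intersection theory}, in Complex analysis and geometry, Plenum (1993).

\bibitem{eh} Y. Eliashberg and H. Hofer, \emph{Unseen symplectic boundaries}, in Manifolds and geometry (Pisa, 1993), Cambridge Univ. Press (1996).

\bibitem{fhw} A. Floer, H. Hofer and K. Wysocki, \emph{Applications of symplectic homology I}, Math. Z. 217 (1994).

\bibitem{gray} B. Gray, \emph{Spaces of the same $n$--type, for all $n$}, Topology 5 (1966).

\bibitem{gromov} M. Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985).

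\bibitem{gz} Y. Guggisberg and F. Ziltener, \emph{Recognition of objects through symplectic capacities}, Differential Geom. Appl. (2022).

\bibitem{gu} J. Gutt and M. Usher, \emph{Symplectically knotted codimension-zero embeddings of domains in $\R^4$}, Duke Math. J. 168 (2019).

\bibitem{kl} E. Kerman and Y. Liang, \emph{On symplectic capacities and their blind spots}, arXiv preprint (2021).

\bibitem{lms} J. Latschev, D. McDuff and F. Schlenk, \emph{The Gromov width of 4-dimensional tori}, Geom. Topol. 17 (2013).

\bibitem{mcduff} D. McDuff, \emph{Symplectic embeddings of 4-dimensional ellipsoids}, J. Topol. 2 (2009).

\bibitem{ms} D. McDuff and D. Salamon, \emph{$J$--holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc. (2012).

\bibitem{mt} D. McDuff and L. Traynor, \emph{The 4-dimensional symplectic camel and related results}, in Symplectic geometry, LMS Lecture Note Ser. 192 (1993).

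\bibitem{pv} \'A. Pelayo and S. V\~u Ng\d{o}c, \emph{Hofer's question on intermediate symplectic capacities}, Proc. Lond. Math. Soc. 110 (2015).

\bibitem{prsz} L. Polterovich, D. Rosen, K. Samvelyan and J. Zhang, \emph{Topological persistence in geometry and analysis}, Amer. Math. Soc. (2020).

\bibitem{ransford} T. Ransford, \emph{Potential theory in the complex plane}, Cambridge Univ. Press (1995).

\bibitem{schlenk} F. Schlenk, \emph{Symplectic embedding problems, old and new}, Bull. Amer. Math. Soc. 55 (2018).

\bibitem{usher} M. Usher, \emph{Symplectic Banach--Mazur distances between subsets of $\C^n$}, J. Topol. Anal. 14 (2022).

\end{thebibliography}

\end{document}
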